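\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Impossibility of dimension reduction in $\ell_1$\\ with small average distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lipschitz maps from an $n$-point subset of $\ell_1$ into $\ell_1^k$ are considered which are only required to preserve the average distance. The known counterexamples to dimension reduction in $\ell_1$ do not rule out a Johnson--Lindenstrauss lemma in this weak sense. It is shown that no such lemma holds: the average distortion can be of order at least $\sqrt{\log n}/\log(k\log n)$. Constant average distortion therefore requires dimension $\exp(\Omega(\sqrt{\log n}))$. For polylogarithmic $k$ the bound is optimal up to a factor $\log\log n$, since average distortion $O(\sqrt{\log n})$ is already attainable on the real line. Similar bounds are proved for all target norms with an unconditional basis and for $\ell_p$, $1<p\le2$. For maps that are Lipschitz on the whole of $\ell_1$, the dimension must be polynomial in $n$.
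\end{abstract}

\section{Introduction}

Dimension reduction is a basic tool wherever distances between many points of a high-dimensional space have to be handled. By the lemma of \citet{JL}, any $n$ points of a Euclidean space embed with constant distortion into dimension $O(\log n)$. The survey by \citet{Naor18} gives a broad account of the subject.

In $\ell_1$ the situation is different. \citet{BC} found $n$-point subsets of $\ell_1$ whose embeddings into $\ell_1^k$ with distortion $D$ need $k\ge n^{c/D^2}$; see also \citet{LN}, \citet{LMN}, \citet{ACNN}, and \citet{Regev}. Dimension $O(n)$ always suffices \citep{NR}. For recent upper and lower bounds in $\ell_p$ with $p>1$, we refer to \citet{OpenAI} and \citet{NaorRen}.

These results concern the worst pair of points. In graph partitioning and in nearest neighbor search it is often enough to have a Lipschitz map that preserves the \emph{average} distance \citep[see e.g.][]{Rab,ARV,KNT}. For general metric spaces, dimension reduction is impossible even in this sense \citep{Naor18}. The examples are expanders, however, and these are far from $\ell_1$. In the present paper we discuss whether subsets of $\ell_1$ admit dimension reduction on average. To our knowledge, even dimension $O(\log n)$ with constant average distortion had not been excluded.

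\subsection{The problem and the main notions}

We first define average distortion and explain why the classical examples do not answer the question. Then we describe the results and the idea of the proof.

\subsection*{Average distortion}

Let $(X,d)$ be a finite metric space and $Y$ a normed space. Following \citet{Rab}, we set
\[
\av(X,Y)=\inf_F\ \Lip(F)\,\frac{\sum_{x,y\in X}d(x,y)}{\sum_{x,y\in X}\|F(x)-F(y)\|},
\]
where $F$ runs over the nonconstant maps from $X$ to $Y$. This quantity is at least one and at most the bi-Lipschitz distortion of $X$ in $Y$. By \citet{ARV} and \citet{Rab}, every $n$-point set $X\subset\ell_1$ satisfies
\begin{equation}\label{eq:ARV}
\av(X,\R)\le C\sqrt{\log n}.
\end{equation}
The question is how much is gained when $\R$ is replaced by $\ell_1^k$.

\begin{example}[The classical examples are easy on average]\label{ex:classical}\leavevmode
\begin{itemize}
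\item[(1)] The bounds of \citet{BC} and \citet{LMN} use the diamond and Laakso graphs. These graphs are planar, and planar metrics embed into $\R$ with constant average distortion \citep{Rab}.
\item[(2)] For the cube $X=\{0,1\}^m$, the Poincar\'e inequality and a comparison of $\ell_1^k$ with $\ell_2^k$ give $\av(X,\ell_1^k)\ge\sqrt{m/(2k)}$. But $X$ lies isometrically in dimension $m=\log_2|X|$.
\end{itemize}
\end{example}

\subsection*{Lower bounds from hyperplane arrangements}

Our main result, Theorem~\ref{thm:main}, provides for all $n\ge16$ and $k\ge1$ an $n$-point set $X\subset\ell_1$ with
\begin{equation}\label{eq:intro}
\av(X,\ell_1^k)\ge c\,\frac{\sqrt{\log n}}{\log(k\log n)}.
\end{equation}
Hence average distortion $D$ can be guaranteed only if
\[
k\ge\frac{\exp(c\sqrt{\log n}/D)}{\log n}.
\]
By \eqref{eq:ARV} and \eqref{eq:intro}, polylogarithmically many dimensions are, in the worst case, no better than a single one, apart from a factor $O(\log\log n)$.

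The set $X$ is built from the sign vectors of an arrangement of $N$ hyperplanes in $\R^m$, where $N$ is much larger than $m$. A function on these sign vectors is a step function on $\R^m$. After smoothing, its gradient is a linear combination of the $N$ normal vectors, and the coefficients are averages of its jumps. For well-spread normals such a combination is short, unless a few coefficients dominate. The $k$ coordinates of a Lipschitz map can be concentrated in this way on only a small part of the hyperplanes when $k$ is much smaller than $N$.

The closest precedent is linear. \citet{FJS} showed that an operator of bounded norm on $L_1$ which fixes an $m$-dimensional Euclidean subspace must have rank exponential in $m$. Smoothing a Lipschitz map in order to apply a linear obstruction is a classical device \citep[e.g.][]{JL,Bourgain}, and hyperplane tessellations are a standard link between Euclidean and Hamming geometry \citep[e.g.][]{PV}. The new point is that the cells of the arrangement already suffice for the smoothing argument. There are at most $(N+1)^m$ of them, whereas a net in $\ell_1^N$ has exponentially many points in $N$.

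\medskip

Section~\ref{s2} introduces the arrangement and its sign vectors. In Section~\ref{s3} we bound the average distance under Lipschitz maps on this set. Section~\ref{s4} contains \eqref{eq:intro}, its versions for other target spaces, a bound in terms of the ambient dimension, and a polynomial bound for maps defined on all of $\ell_1$. Section~\ref{s5} states what remains open. Two standard lemmas are proved in the Appendix.

\medskip

Throughout, $c$ and $C$ denote positive absolute constants whose values may change, and logarithms are natural. We write $|\cdot|$ for the Euclidean norm and $g,g'$ for independent standard Gaussian vectors in $\R^m$. For a probability measure $\mu$ on a finite set $S$ and a map $F$ from $S$ to a normed space, we put
\[
\Delta_\mu(F)=\sum_{s,t\in S}\mu(s)\mu(t)\,\|F(s)-F(t)\|.
\]

\section{A hyperplane arrangement and its set of sign vectors}\label{s2}

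In this section we fix integers $2\le m\le N$ and set
\begin{equation}\label{eq:theta}
\theta=4\sqrt{\frac{\log(10N)}{m}}.
\end{equation}

\subsection{The normal vectors}

The following lemma makes precise what we mean by well-spread normals. Its proof is the usual net argument.

\begin{lemma}\label{lem:normals}
There are pairwise nonparallel unit vectors $v_1,\ldots,v_N\in\R^m$ such that for all $w\in\R^N$,
\begin{equation}\label{eq:normals}
\Big|\sum_{i=1}^N w_iv_i\Big|\le\theta\Big(\sum_{i=1}^N|w_i|+m\max_{i}|w_i|\Big).
\end{equation}
\end{lemma}

\begin{proof}
Choose the $v_i$ independently and uniformly from the unit sphere. As $m\ge2$, they are almost surely pairwise nonparallel. For a unit vector $u$ the variable $\ip{v_i}{u}$ is symmetric, and
\[
\E\ip{v_i}{u}^{2j}=\frac{(2j-1)!!}{m(m+2)\cdots(m+2j-2)}\le\frac{(2j-1)!!}{m^j}.
\]
Thus $\E\exp(t\ip{v_i}{u})\le\exp(t^2/(2m))$ for all $t\in\R$.

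Let $W=\{w\in\R^N:\|w\|_\infty\le1,\ \|w\|_1\le m\}$. Its extreme points have exactly $m$ entries equal to $\pm1$ and all others equal to zero, so there are at most $(2N)^m$ of them. For such a point $w$, a unit vector $u$, and $r>0$,
\[
\mathbb P\Big(\sum_i w_i\ip{v_i}{u}>r\Big)\le e^{-r^2/2}.
\]
Let $U$ be a $1/2$-net of the unit sphere with at most $5^m$ points, and take $r=2\sqrt{m\log(10N)}$. Since $(10N)^me^{-r^2/2}<1$, with positive probability $\sum_iw_i\ip{v_i}{u}\le r$ for all extreme points $w$ and all $u\in U$.

Every $z\in\R^m$ satisfies $|z|\le2\max_{u\in U}\ip{z}{u}$. By convexity, $|\sum_iw_iv_i|\le2r=\theta m$ for all $w\in W$. Dividing an arbitrary $w\ne0$ by $\max\{\|w\|_\infty,\|w\|_1/m\}$ yields \eqref{eq:normals}.
\end{proof}

\subsection{The sign vectors and their distances}

We fix vectors as in Lemma~\ref{lem:normals} and denote by $H_i$ the hyperplane orthogonal to $v_i$.

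\begin{definition}\label{def:S}
For $x\in\R^m\setminus\bigcup_iH_i$ let
\[
\sigma(x)=\big(\mathbf 1\{\ip{v_i}{x}>0\}\big)_{i=1}^N\in\{0,1\}^N.
\]
We call the range $S=S(m,N)$ of $\sigma$ the \emph{set of sign vectors}. It carries the metric $d(s,t)=\|s-t\|_1/N$ and the law $\mu$ of $\sigma(g)$. The open convex cones $\sigma^{-1}(s)$, $s\in S$, are the \emph{cells}.
\end{definition}

After scaling by $1/N$, we regard $S$ as a subset of $\ell_1$ of diameter at most one.

\begin{lemma}\label{lem:S}\leavevmode
\begin{itemize}
\item[(a)] The Vapnik--Chervonenkis dimension of $S$ is at most $m$, and $|S|\le(N+1)^m$.
\item[(b)] We have $\E\,d(\sigma(g),\sigma(g'))=1/2$.
\item[(c)] For $\delta>0$, we have $\E\,d(\sigma(g),\sigma(g+\delta g'))\le\delta/\pi$.
\item[(d)] Almost every $y\in H_i$ lies on the boundary of exactly two cells. Their inner normals at $y$ are $v_i$ and $-v_i$, and their sign vectors $\sigma_i^+(y)$ and $\sigma_i^-(y)$ are at distance $1/N$.
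\end{itemize}
\end{lemma}

\begin{proof}
(a) Any $m+1$ of the vectors satisfy a nontrivial relation $\sum_ic_iv_i=0$. No $x$ has $c_i\ip{v_i}{x}>0$ for all $i$ with $c_i\ne0$, so these $m+1$ coordinates are not shattered. The Sauer--Shelah lemma gives $|S|\le\sum_{j\le m}\binom Nj\le(N+1)^m$.

(b) and (c) Let $Z,Z'$ be independent standard normal variables. The signs of $Z$ and $Z'$ differ with probability $1/2$. Those of $Z$ and $Z+\delta Z'$ differ with probability $\arctan(\delta)/\pi$. Apply this to each coordinate.

(d) As the hyperplanes are distinct, almost every point of $H_i$ lies on no other one. Near such a point only the $i$-th sign changes.
\end{proof}

\section{Lipschitz maps on the set of sign vectors}\label{s3}

Let $Y=(\R^k,\|\cdot\|)$ be a normed space and $F:S\to Y$ a $1$-Lipschitz map. Our aim is an upper bound on $\Delta_\mu(F)$.

\subsection{The gradient of the smoothed map}

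Put $\delta=m^{-1/2}$ and define
\[
\phi(x)=(\phi_1(x),\ldots,\phi_k(x))=\E\,F(\sigma(x+\delta g')),\qquad x\in\R^m.
\]

\begin{lemma}\label{lem:grad}
The map $\phi$ is smooth. For every $x\in\R^m$ there are vectors $w_i(x)=(w_{ia}(x))_{a=1}^k\in Y$, $i=1,\ldots,N$, with the following properties.
\begin{itemize}
\item[(a)] For $a=1,\ldots,k$, we have $\nabla\phi_a(x)=\sum_{i=1}^Nw_{ia}(x)\,v_i$.
\item[(b)] For every $i$, we have $\|w_i(x)\|\le\sqrt m/(N\sqrt{2\pi})$.
\item[(c)] We have $\E\sum_{i=1}^N\|w_i(g)\|\le1/\sqrt{2\pi}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\gamma$ be the density of $\delta g'$. Then
\[
\phi(x)=\sum_{s\in S}F(s)\int_{\sigma^{-1}(s)}\gamma(y-x)\,dy,
\]
which is smooth. For a cell $K$ with inner unit normal $\nu$, the divergence theorem gives
\[
\nabla_x\int_K\gamma(y-x)\,dy=\int_{\partial K}\gamma(y-x)\,\nu(y)\,dy,
\]
where the last integral is taken with respect to surface measure. We sum over the cells and collect the contributions of each hyperplane. By Lemma~\ref{lem:S}(d) this yields (a) with
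\[
w_i(x)=\int_{H_i}\big(F(\sigma_i^+(y))-F(\sigma_i^-(y))\big)\,\gamma(y-x)\,dy.
\]
The difference in the integrand has norm at most $1/N$. Denoting by $\rho$ the centered normal density on $\R$ with variance $\delta^2$, we obtain
\[
\|w_i(x)\|\le\frac1N\int_{H_i}\gamma(y-x)\,dy=\frac{\rho(\ip{v_i}{x})}{N}.
\]
Now (b) follows from $\rho\le1/(\delta\sqrt{2\pi})$, and (c) from $\E\rho(\ip{v_i}{g})=(2\pi(1+\delta^2))^{-1/2}$.
\end{proof}

\subsection{The average distance in an unconditional norm}

We apply Lemma~\ref{lem:normals} to each coordinate of $\phi$ separately. To recombine the coordinates we assume that $Y$ is \emph{unconditional}; i.e., $\|y\|\le\|z\|$ whenever $|y_a|\le|z_a|$ for all $a$. Two parameters of $Y$ enter the estimate.

\begin{definition}\label{def:par}
Let $Y=(\R^k,\|\cdot\|)$ be unconditional.
\begin{itemize}
\item[(a)] Let $\kappa(Y)$ be the least $\kappa\ge1$ such that every centered Gaussian vector $\xi$ in $\R^k$ satisfies
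\[
\E\|\xi\|\le\kappa\,\big\|\big((\E\xi_a^2)^{1/2}\big)_a\big\|.
\]
\item[(b)] Let $\lambda_N(Y)$ be the largest value of $\|(\max_i|y_{ia}|)_a\|$ over $y_1,\ldots,y_N$ in the unit ball of $Y$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:par}\leavevmode
\begin{itemize}
\item[(a)] For every unconditional $Y$ of dimension $k$, we have $\kappa(Y)\le\sqrt{2\log(2k)}$ and $\lambda_N(Y)\le k$.
\item[(b)] For $1\le p\le2$, we have $\kappa(\ell_p^k)=1$ and $\lambda_N(\ell_p^k)\le N^{1/p}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $\xi_a=s_aZ_a$ with $s_a\ge0$ and $Z_a$ standard normal. Then $\|\xi\|\le\|(s_a)_a\|\max_a|Z_a|$, and $\E\max_a|Z_a|\le\sqrt{2\log(2k)}$. The vector $(\max_i|y_{ia}|)_a$ is a sum of $k$ multiples of basis vectors, each of norm at most one.

(b) As $\E|Z_a|^p\le1$, Jensen's inequality gives $\E\|\xi\|_p\le(\sum_as_a^p)^{1/p}$. Moreover, $\sum_a\max_i|y_{ia}|^p\le\sum_i\|y_i\|_p^p\le N$.
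\end{proof}

All our lower bounds follow from the next inequality. Recall from Lemma~\ref{lem:S}(b) that the average distance in $S$ is $1/2$.

\begin{proposition}\label{prop:main}
Let $Y$ be a finite-dimensional unconditional space. Every $1$-Lipschitz map $F:S(m,N)\to Y$ satisfies
\begin{equation}\label{eq:main}
\Delta_\mu(F)\le\kappa(Y)\,\theta\,\Big(1+\frac{m^{3/2}\lambda_N(Y)}{N}\Big).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:S}(c), $\E\|F(\sigma(g))-\phi(g)\|\le\delta/\pi$. Hence
\begin{equation}\label{eq:step1}
\Delta_\mu(F)\le\frac{2\delta}{\pi}+\E\|\phi(g)-\phi(g')\|.
\end{equation}
Given $g$, the vector $(\ip{\nabla\phi_a(g)}{g'})_a$ is centered Gaussian, and its coordinates have standard deviations $|\nabla\phi_a(g)|$. Lemma~\ref{lem:MP} and Definition~\ref{def:par}(a) therefore give
\begin{equation}\label{eq:step2}
\E\|\phi(g)-\phi(g')\|\le\frac\pi2\,\kappa(Y)\,\E\big\|\big(|\nabla\phi_a(g)|\big)_a\big\|.
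\end{equation}
By Lemmas~\ref{lem:normals} and \ref{lem:grad}(a), for all $x$ and $a$,
\[
|\nabla\phi_a(x)|\le\theta\Big(\sum_i|w_{ia}(x)|+m\max_i|w_{ia}(x)|\Big).
\]
Using unconditionality, the triangle inequality, and Definition~\ref{def:par}(b), we find
\[
\big\|\big(|\nabla\phi_a(x)|\big)_a\big\|\le\theta\Big(\sum_i\|w_i(x)\|+m\,\lambda_N(Y)\max_i\|w_i(x)\|\Big).
\]
We take $x=g$ and apply Lemma~\ref{lem:grad}(b), (c). Together with \eqref{eq:step1} and \eqref{eq:step2} this yields
\[
\Delta_\mu(F)\le\frac{2\delta}{\pi}+\sqrt{\frac\pi8}\,\kappa(Y)\,\theta\,\Big(1+\frac{m^{3/2}\lambda_N(Y)}N\Big).
\]
Since $2\delta/\pi\le\theta/4$ and $\sqrt{\pi/8}\le3/4$, we arrive at \eqref{eq:main}.
\end{proof}

\section{Lower bounds for dimension reduction}\label{s4}

We now choose $m$ and $N$ in three different ways. The measure $\mu$ is converted into a uniform one by Lemma~\ref{lem:unif}.

\subsection{Bounds in terms of the number of points}

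\begin{theorem}\label{thm:main}
Let $n\ge16$.
\begin{itemize}
\item[(a)] For every $k\ge1$ there is an $n$-point set $X\subset\ell_1$ such that
\[
\av(X,\ell_1^k)\ge c\,\frac{\sqrt{\log n}}{\log(k\log n)}.
\]
\item[(b)] The same set satisfies, for every unconditional space $Y$ of dimension $k$,
\[
\av(X,Y)\ge c\,\frac{\sqrt{\log n}}{(\log(k\log n))^{3/2}}.
\]
\item[(c)] For every $1<p\le2$ there is an $n$-point set $X\subset\ell_1$ such that
\[
\av(X,\ell_p)\ge c\,(p-1)\,\frac{\sqrt{\log n}}{\log\log n}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
Write $L=\log n$. Let $N=\lceil kL^2\rceil$ in (a) and (b), and $N=\lceil L^{2p/(p-1)}\rceil$ in (c). In all cases set
\[
m=\Big\lfloor\frac{L}{2\log(N+1)}\Big\rfloor.
\]
In (c) it suffices to treat $Y=\ell_p^j$ uniformly in $j$, since a map into $\ell_p$ is the limit of its coordinate truncations. We claim that in all three cases
\begin{equation}\label{eq:claim}
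\av(X,Y)\ge\frac{c\sqrt L}{\kappa(Y)\log N}
\end{equation}
for an $n$-point set $X$ depending only on $n$ and $N$.

If $m<2$, then $L<4\log(N+1)$. The right-hand side of \eqref{eq:claim} is then at most one for small $c$, and any $X$ will do.

Assume that $m\ge2$. Then $m\le L\le N$ and $m\ge L/(4\log(N+1))$, so
\[
\theta\le C\,\frac{\log N}{\sqrt L}.
\]
By Lemma~\ref{lem:par} and the choice of $N$, we have $\lambda_N(Y)/N\le L^{-2}\le m^{-3/2}$. Proposition~\ref{prop:main} thus gives $\Delta_\mu(F)\le2\kappa(Y)\theta$ for all $1$-Lipschitz maps $F:S\to Y$.

By Lemma~\ref{lem:S}(a), $|S|\le\sqrt n$, so $\eta:=|S|/n\le n^{-1/2}\le1/4$. Let $X$ be the set from Lemma~\ref{lem:unif}. Its average distance is at least $(1-\eta)^2/2\ge1/4$. Under a $1$-Lipschitz map into $Y$ the average distance becomes at most
\[
2\kappa(Y)\theta+4\eta\le C\,\kappa(Y)\,\frac{\log N}{\sqrt L}.
\]
This proves \eqref{eq:claim}.

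Finally, $\log N\le C\log(kL)$ in (a) and (b), and $\log N\le C(\log L)/(p-1)$ in (c). Inserting the bounds on $\kappa(Y)$ from Lemma~\ref{lem:par} completes the proof.
\end{proof}

\begin{remark}\leavevmode
\begin{itemize}
\item[(i)] By \eqref{eq:ARV} and part (a), the largest value of $\av(X,\ell_1^k)$ over $n$-point sets $X\subset\ell_1$ is $(\log n)^{1/2-o(1)}$ whenever $\log k\le(\log n)^{o(1)}$.
\item[(ii)] For the target $\ell_p$ the cube gives the lower bound $c(\log n)^{1-1/p}$. Part (c) and \eqref{eq:ARV} show that the correct exponent is $1/2$ for every fixed $1<p\le2$.
\item[(iii)] Every $k$-dimensional subspace of $\ell_1$ embeds linearly into $\ell_1^{O(k)}$ with constant distortion \citep{RR}. So (a) extends to all such subspaces as targets.
\end{itemize}
\end{remark}

\subsection{Bounds in terms of the ambient dimension}

The diamond graphs give subsets of $\ell_1^N$ that need dimension $N^{c/D^2}$ for distortion $D$. With quasi-polynomially many points, the exponent can be raised to $1-o(1)$ for every fixed $D$.

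\begin{theorem}\label{thm:ambient}
Let $N\ge2$ and $D\ge1$. There is a set $S\subseteq\{0,1\}^N$ with $\log|S|\le CD^2(\log N)^2$ such that every embedding of $S$ into $\ell_1^k$ with bi-Lipschitz distortion at most $D$ has
\[
k\ge\frac{cN}{D^3(\log N)^{3/2}}.
\]
\end{theorem}

\begin{proof}
Let $m=\lceil300D^2\log(10N)\rceil$. If $m>N$, the asserted bound is at most one for small $c$. Otherwise take $S=S(m,N)$, whose size is bounded by Lemma~\ref{lem:S}(a). We have $2\theta<1/(2D)$.

Scale the embedding $F$ to be $1$-Lipschitz. Then $\Delta_\mu(F)\ge1/(2D)$ by Lemma~\ref{lem:S}(b). Proposition~\ref{prop:main} and Lemma~\ref{lem:par} force $m^{3/2}k>N$.
\end{proof}

\subsection{Bounds for maps defined on the whole space}

The Johnson--Lindenstrauss map is linear and therefore defined on the whole space. Polynomial lower bounds for linear maps on $\ell_1$, in terms of the worst pair, are due to \citet{CS} and \citet{LMN}. Here we allow nonlinear maps and ask only for the average distance, but we measure the Lipschitz constant on all of $\ell_1$. A net in $S$ can then take the place of $S$.

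We use the packing bound of \citet{Haussler}. If $S\subseteq\{0,1\}^N$ has Vapnik--Chervonenkis dimension at most $m$ and $0<\varepsilon\le1$, then every $\varepsilon$-separated subset of $(S,d)$ has at most $e(m+1)(2e/\varepsilon)^m$ points.

\begin{theorem}\label{thm:global}
Let $n\ge16$ and $D\ge2$. There is an $n$-point set $X\subset\ell_1$ with the following property. If $F:\ell_1\to\ell_1^k$ is $1$-Lipschitz and
\begin{equation}\label{eq:global}
\sum_{x,y\in X}\|F(x)-F(y)\|_1\ge\frac1D\sum_{x,y\in X}\|x-y\|_1,
\end{equation}
then
\[
k\ge c\,\frac{n^{c/(D^2\log D)}}{(\log n)^{3/2}}.
\]
\end{theorem}

\begin{proof}
For sufficiently small absolute constants $c_1,c_2>0$ set
\[
\varepsilon=\frac1{100D},\qquad m=\Big\lfloor\frac{c_1\log n}{\log D}\Big\rfloor,\qquad N=\big\lfloor e^{c_2m/D^2}\big\rfloor.
\]
If $m<2$ or $N<\max\{m,10\}$, the asserted bound is at most one for small $c$. We may therefore assume that $m\ge2$ and $N\ge\max\{m,10\}$. Then $\log(10N)\le2c_2m/D^2$, so $2\theta\le\varepsilon$ for small $c_2$.

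Let $S'$ be a maximal $\varepsilon$-separated subset of $S=S(m,N)$. By Lemma~\ref{lem:S}(a) and Haussler's bound, $|S'|\le(CD)^m$. Hence $\eta:=|S'|/n\le\varepsilon$ for small $c_1$. Let $\mu'$ be the image of $\mu$ under a nearest point map from $S$ to $S'$; this map moves every point by at most $\varepsilon$. Apply Lemma~\ref{lem:unif} to $(S',\mu')$ to obtain $X$. The average distance in $X$ is at least $(1-\eta)^2(1/2-2\varepsilon)\ge1/4$.

Suppose that $m^{3/2}k\le N$. Since $F$ is $1$-Lipschitz on $\ell_1$, the map $F_0=F(\cdot,0)$ is $1$-Lipschitz on all of $S$. Proposition~\ref{prop:main} gives
\[
\Delta_{\mu'}(F_0)\le\Delta_\mu(F_0)+2\varepsilon\le3\varepsilon.
\]
By Lemma~\ref{lem:unif}(b), the average of $\|F(x)-F(y)\|_1$ over $X$ is at most $7\varepsilon<1/(4D)$. This contradicts \eqref{eq:global}. Thus $k>N/m^{3/2}$, which implies the assertion.
\end{proof}

\section{Conclusion}\label{s5}

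We considered dimension reduction in $\ell_1$ under the weak requirement that a Lipschitz map preserve the average distance. The sign vectors of a hyperplane arrangement show that polylogarithmic dimension is insufficient even then. For such dimensions the optimal average distortion lies between $c\sqrt{\log n}/\log\log n$ and $C\sqrt{\log n}$.

Two quantitative questions are not settled here. One is the remaining factor $\log\log n$. The other is whether the dimension $\exp(\Omega(\sqrt{\log n}))$, which we proved necessary for constant average distortion, is also of the right order.

\appendix
\section{Appendix}

\subsection{The Gaussian Poincar\'e inequality for vector-valued maps}

The following inequality and its proof are due to Maurey and Pisier \citep[see][]{Pisier}.

\begin{lemma}\label{lem:MP}
Let $\phi:\R^m\to\R^k$ be smooth with bounded derivative. For every norm on $\R^k$,
\[
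\E\|\phi(g)-\phi(g')\|\le\frac\pi2\,\E\big\|\big(\ip{\nabla\phi_a(g)}{g'}\big)_a\big\|.
\]
\end{lemma}

\begin{proof}
Let $g_t=g\sin t+g'\cos t$ and $\dot g_t=g\cos t-g'\sin t$. Then
\[
\phi(g)-\phi(g')=\int_0^{\pi/2}\big(\ip{\nabla\phi_a(g_t)}{\dot g_t}\big)_a\,dt,
\]
and $(g_t,\dot g_t)$ has the same law as $(g,g')$ for every $t$. Take norms and expectations.
\end{proof}

\subsection{Passage to the uniform distribution}

\begin{lemma}\label{lem:unif}
Let $S\subset\ell_1$ be a finite set of diameter at most one with a probability measure $\mu$. Let $n\ge|S|$ and $\eta=|S|/n$. There is an $n$-point set $X\subset\ell_1\oplus_1\R\cong\ell_1$ containing $S\times\{0\}$ with the following properties.
\begin{itemize}
\item[(a)] We have $n^{-2}\sum_{x,y\in X}\|x-y\|_1\ge(1-\eta)^2\Delta_\mu(\mathrm{id})$.
\item[(b)] Every $1$-Lipschitz map $F$ from $X$ to a normed space satisfies
\[
n^{-2}\sum_{x,y\in X}\|F(x)-F(y)\|\le\Delta_\mu(F(\cdot,0))+4\eta.
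\]
\end{itemize}
\end{lemma}

\begin{proof}
The integers $\lfloor(n-|S|)\mu(s)\rfloor+1$, $s\in S$, add up to at most $n$. Increase them to integers $n_s$ with sum $n$, and set
\[
X=\{(s,j\eta/n):s\in S,\ j=0,\ldots,n_s-1\}.
\]
Since $n_s/n\ge(1-\eta)\mu(s)$, the first component of a uniform point of $X$ has law $(1-\eta)\mu+\eta\nu$ for some probability measure $\nu$ on $S$. This gives (a).

For (b), replacing the second components of $x$ and $y$ by zero changes $\|F(x)-F(y)\|$ by at most $2\eta$. The terms involving $\nu$ have total weight at most $2\eta$, and $F(S\times\{0\})$ has diameter at most one.
\end{proof}

\end{document}
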